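\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\he}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\GL}{\Gamma_{\mathrm L}}
\newcommand{\GR}{\Gamma_{\mathrm R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\uc}{\mathrm{UC}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
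\newcommand{\db}[1]{\frac{\dd #1}{2\pi\ii}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Res}{Res}

\title{Multipoint distributions of the KPZ fixed point and its geodesics\\ with general initial conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The KPZ fixed point is the value of a variational problem in the directed landscape. Liao and Liu computed its space-time multipoint distributions for compactly supported initial conditions. Their formula describes the optimal values, but not the paths that attain them.

We compute the joint law of the two. The geodesics ending at $m$ space-time points are ordered from left to right by a random permutation. For each value of this permutation, we express the joint density of the heights through contour integrals of a Fredholm determinant. The formula holds for every upper semicontinuous initial condition of subquadratic growth. It gives all finite-dimensional distributions of the geodesics, of their starting points and of the competition interfaces, jointly with the heights. The proof rests on a Bethe vector for TASEP with marked interfaces, on which the time evolution and the observations act by explicit linear maps.
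\end{abstract}

\section{Introduction}

\subsection{Background}

The KPZ fixed point, constructed in \cite{MQR}, is the conjectural scaling limit of the height functions in the Kardar--Parisi--Zhang universality class. By \cite{NQR}, it can be realized in the directed landscape $\cL$ of \cite{DOV} as
\begin{equation}\label{eq:var}
\he(\alpha,\tau)=\max_{x\in\R}\{\h(x)+\cL(x,0;\alpha,\tau)\},\qquad \he(\cdot,0)=\h .
\end{equation}
The optimizing paths are the geodesics from $\h$. They form a planar forest whose branches are separated by competition interfaces. These interfaces are the scaling limits of second class particles in the totally asymmetric simple exclusion process (TASEP) \cite{RV}.

The law of the heights at one time is given by a Fredholm determinant \cite{MQR}. At several times, formulas were found for the narrow wedge initial condition in \cite{JR,Liu} and for the flat one in \cite{Liu}; see \cite{Rah} for further special cases and \cite{BL,BLL} for the periodic model. The work closest to ours is that of Liao and Liu \cite{LL}. For compactly supported $\h$, their Theorem 1.2 expresses $\prob(\bigcap_\ell\{\he(\alpha_\ell,\tau_\ell)\le\beta_\ell\})$ as a contour integral of a Fredholm determinant. They leave initial conditions of unbounded support as an open problem.

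Exact formulas for the optimizers are scarcer. The endpoint of one point-to-line geodesic was treated in \cite{MFQR,Schehr}. Liu \cite{LiuGeo} found the joint density of one location on one point-to-point geodesic and the lengths of its two pieces. Rahman and Vir\'ag \cite{RV} described the law of a competition interface at one time through a concave majorant.

Here we strengthen the theorem of Liao and Liu so that it records, along with the heights, the positions of any number of geodesics at any number of times.

\subsection{Main results}

As in \cite{LL}, let $\uc$ be the set of upper semicontinuous functions $\h:\R\to[-\infty,\infty)$ with $\h\not\equiv-\infty$ and $\limsup_{|x|\to\infty}\h(x)/x^2\le0$. Write $(\alpha,\tau)\prec(\alpha',\tau')$ if $\tau<\tau'$, or if $\tau=\tau'$ and $\alpha<\alpha'$. Fix $\h\in\uc$ and points
\[
q_1\prec\cdots\prec q_m,\qquad q_\ell=(\alpha_\ell,\tau_\ell)\in\R\times[0,\infty).
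\]
Let $r$ be the number of points with $\tau_\ell=0$, and assume $0\le r<m$. For $0\le\tau<\tau_\ell$, the position at time $\tau$ of the geodesic from $\h$ to $q_\ell$ is
\begin{equation}\label{eq:gamma}
\gamma_\ell(\tau):=\operatorname*{argmax}_{x\in\R}\{\he(x,\tau)+\cL(x,\tau;q_\ell)\}.
\end{equation}
This maximizer is almost surely unique (Lemma \ref{lm:unique}). We also put $\gamma_\ell(\tau_\ell):=\alpha_\ell$. Call a permutation $\sigma\in S_m$ \emph{admissible} if $\sigma_1<\cdots<\sigma_r$, and define
\[
E_\sigma:=\big\{\text{for all }j<\ell:\ \gamma_\ell(\tau_j)>\alpha_j\text{ if and only if }\sigma_\ell>\sigma_j\big\}.
\]
This event specifies on which side each geodesic passes each of the earlier points.

\begin{thm}\label{thm:main}
Let $\h\in\uc$. Almost surely, $E_\sigma$ occurs for exactly one admissible $\sigma$. For each admissible $\sigma$, the measure $\prob\big(E_\sigma\cap\{(\he(q_\ell))_{r<\ell\le m}\in\cdot\,\}\big)$ on $\R^{m-r}$ has the density
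\begin{equation}\label{eq:main}
\mathsf p_\sigma(\beta_{r+1},\ldots,\beta_m)=\cT_\sigma\left[\prod_{\ell=r+1}^m\oint_{|z_\ell|=1}\frac{\dd z_\ell}{2\pi\ii z_\ell}\oint_{|y_\ell|=1}\frac{\dd y_\ell}{2\pi\ii y_\ell^2}\ \DD_{\h,\sigma}\right].
\end{equation}
Here $\DD_{\h,\sigma}$ is the Fredholm determinant of Definition \ref{def:D}. It depends on finitely many spectral variables on a circle, and $\cT_\sigma$ is the finite sum of Cauchy integrals over these variables given in Definition \ref{def:T}.
\end{thm}

Summing over $\sigma$ gives the law computed in \cite[Theorem 1.2]{LL}, with no assumption on the support of $\h$. Partial sums give the geodesics.

\begin{cor}
For every set $\mathcal I$ of pairs $(j,\ell)$ with $j<\ell$, and all $\bar\beta_\ell\in\R\cup\{+\infty\}$,
\[
\prob\Bigg(\bigcap_{(j,\ell)\in\mathcal I}\{\gamma_\ell(\tau_j)\le\alpha_j\}\cap\bigcap_{\ell>r}\{\he(q_\ell)\le\bar\beta_\ell\}\Bigg)=\sum_\sigma\int_{\beta_\ell\le\bar\beta_\ell,\ \ell>r}\mathsf p_\sigma(\beta)\,\dd\beta,
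\]
where the sum runs over the admissible $\sigma$ with $\sigma_\ell<\sigma_j$ for all $(j,\ell)\in\mathcal I$.
\end{cor}

Since the points are arbitrary, this covers every finite-dimensional distribution of the heights and the geodesic forest together. Pairs with $\tau_j=0$ give the joint law of the maximizers in \eqref{eq:var}. Moreover, $\gamma_\ell(\tau_j)>\alpha_j$ says that $q_\ell$ lies to the right of the competition interface started at $q_j$. So the corollary also gives the multi-time joint law of any number of interfaces.

\subsection{Outline of the proof and some discussions}

Our general route is that of \cite{LL}: an exact formula for TASEP, a limit for finitely many narrow wedges, and an approximation argument. The initial condition enters through Brownian hitting expectations, an idea from \cite{MQR}. The TASEP formula of \cite{Liu} used in \cite{LL} does not see interfaces, so we derive a different one.

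We represent an interface by a marker in a gap between particles, following the hole--particle pair of Ferrari and Pimentel \cite{FP}. Each marker multiplies part of the determinantal Bethe vector of Sch\"utz \cite{Sch} by a linear factor that depends on a spectral variable. Vectors of this nested kind are familiar from the two-species TASEP \cite{CS,dGMW}. The main step is Lemma \ref{lm:key}. After an explicit linear operation, a marker to the left of an observed jump produces a pole on one side of a circle, and a marker to the right produces a pole on the other side. A Cauchy integral then reads off the side and restores the vector, so the observation can be repeated at a later time. Merging of markers is handled by extra discrete values of the spectral variables, in the spirit of Warren's determinant for coalescing Brownian motions \cite{War}. The extraction of coefficients in $z_\ell$ goes back to \cite{BL,JR,Liu}.

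Two limitations should be noted. Our determinant is organized differently from that of \cite{LL}, and we do not transform one into the other algebraically. Also, if $\h$ is cut into pieces, the theorem gives the winning piece and its height at each point, but not the heights produced by the losing pieces. We have not obtained a multi-time formula for the full joint law of fixed points with different initial conditions.

\subsection*{Notation and conventions}

Closed contours are oriented counterclockwise and unbounded contours upwards. We write $[z^n]$ for the coefficient of $z^n$. Brownian motions have variance $2$ per unit time. The constants $c,C>0$ may change from line to line.

\subsection*{Organization of the paper}

Section \ref{sec:formula} defines the right-hand side of \eqref{eq:main}. Section \ref{sec:tasep} proves the formula for TASEP, and Section \ref{sec:conv} takes its limit for finitely many narrow wedges. Section \ref{sec:general} completes the proof of Theorem \ref{thm:main}. Section \ref{sec:special} records two special cases.

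\section{Multipoint distribution formula for the KPZ fixed point}\label{sec:formula}

Fix an admissible $\sigma$. For $r<\ell\le m$ put
\[
\sL_\ell:=\{j<\ell:\sigma_j<\sigma_\ell\},\qquad \sR_\ell:=\{j<\ell:\sigma_j>\sigma_\ell\}.
\]
Let $\T:=\{\lambda:|\lambda-\frac12|=\frac12\}$, and note that $0\in\T$. The spectral variables are
\[
\lambda^{(\ell)}\in\T^{\ell-1}\quad(r<\ell\le m),\qquad \mu^{(\ell)}\in\T^{\ell}\quad(r\le\ell\le m).
\]
For $\lambda\in\T$ let $p_\lambda(\zeta):=1-\lambda\zeta$. Its zero, if any, lies on the line $\Re\zeta=1$. Hence $|p_\lambda(\zeta)|^{\pm1}\le1+|\zeta|$ when $|\Re\zeta|\ge2$.

\subsection{Fredholm determinant representation of $\DD_{\h,\sigma}$}

For $r<\ell\le m$ define $F_\ell(\zeta):=\exp(-\frac13\tau_\ell\zeta^3+\alpha_\ell\zeta^2+\beta_\ell\zeta)$ and the rational functions
\[
U_\ell:=\prod_{j\in\sR_\ell}p_{\lambda^{(\ell)}_j},\quad V_\ell:=\prod_{j\in\sR_\ell}p_{\mu^{(\ell)}_j},\quad \widetilde V_\ell:=p_{\mu^{(\ell)}_\ell}V_\ell,\quad W_\ell:=\frac{\prod_{j\in\sL_\ell}p_{\mu^{(\ell)}_j}}{\prod_{j<\ell}p_{\lambda^{(\ell)}_j}},\quad g_\ell:=\widetilde V_\ell W_\ell,
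\]
\begin{equation}\label{eq:G}
G_\ell(\zeta,\zeta'):=\frac{z_\ell\widetilde V_\ell(\zeta)W_\ell(\zeta')-U_\ell(\zeta)/U_\ell(\zeta')}{\zeta-\zeta'}+y_\ell V_\ell(\zeta)W_\ell(\zeta').
\end{equation}
Let $\mathsf S:=\{r+1,\ldots,m\}\times\{1,2,3\}\times\R_+$. For $\sx=(\ell,i,s)\in\mathsf S$, let $\mathsf a_\sx(\eta)$ and $\mathsf b_\sx(\xi)$ be the $i$-th entries of
\[
\big(-U_\ell(\eta)\e^{-s\eta},\ z_\ell\widetilde V_\ell(\eta)\e^{-s\eta},\ 2y_\ell V_\ell(\eta)\e^{-s}\big)\quad\text{and}\quad\big(\e^{s\xi}/U_\ell(\xi),\ W_\ell(\xi)\e^{s\xi},\ W_\ell(\xi)\e^{-s}\big),
\]
respectively. They are chosen so that
\begin{equation}\label{eq:factor}
G_\ell(\eta,\xi)=\sum_{i=1}^3\int_0^\infty\mathsf a_{(\ell,i,s)}(\eta)\,\mathsf b_{(\ell,i,s)}(\xi)\,\dd s,\qquad \Re\xi<\Re\eta .
\end{equation}

We use the contours $\GL:=-3+\e^{\pm2\pi\ii/3}\R_+$ and $\GR:=3+\e^{\pm\pi\ii/5}\R_+$, with the angles of \cite{LL}. For $\sx=(\ell,i,s)$ we define analytic functions $a^j_\sx$ on $\Re\eta>1$ and $b^j_\sx$ on $\Re\xi<-1$. They vanish for $j\ge\ell$. We set $a_\sx^{\ell-1}:=\mathsf a_\sx/F_\ell$ and $b_\sx^{\ell-1}:=F_\ell\mathsf b_\sx$, and for $j=\ell-1,\ldots,r+1$,
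\begin{equation}\label{eq:rec}
\begin{aligned}
a^{j-1}_\sx(\eta)&:=a^j_\sx(\eta)+\frac1{F_j(\eta)}\int_{\GR}G_j(\eta,\eta')\frac{F_j(\eta')a^j_\sx(\eta')}{z_jg_j(\eta')}\db{\eta'},\\
b^{j-1}_\sx(\xi)&:=b^j_\sx(\xi)+F_j(\xi)\int_{\GL}\frac{b^j_\sx(\xi')}{F_j(\xi')}G_j(\xi',\xi)\db{\xi'}.
\end{aligned}
\end{equation}
Each contour is deformed within its half-plane, if necessary, so that it passes to the right of the point $\eta$ or $\xi$.

\begin{defn}\label{def:D}
Let $\DD_{\h,\sigma}:=\det(\mathrm I+\mathrm K)_{L^2(\mathsf S)}$, understood as a Fredholm series, where
\begin{equation}\label{eq:K}
\mathrm K(\sx,\sx'):=\chi_\h[a^r_{\sx'},b^r_\sx]-\sum_{j=r+1}^{m-1}\int_{\GL}\db\xi\int_{\GR}\db\eta\,\frac{b^j_\sx(\xi)}{F_j(\xi)}\,G_j(\xi,\eta)\,\frac{F_j(\eta)a^j_{\sx'}(\eta)}{z_jg_j(\eta)}.
\end{equation}
The bilinear form $\chi_\h$ is given in Definition \ref{def:chi}.
\end{defn}

\subsubsection{The characteristic form $\chi_\h$}

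In this subsection $\mu_j$ stands for $\mu_j^{(r)}$, and $\mu_0:=0$. Choose $L>0$ larger than $|\alpha_1|,\ldots,|\alpha_r|$. Cut $[-L,L]$ into the intervals $I_0=[-L,\alpha_1]$, $I_1=(\alpha_1,\alpha_2]$, \ldots, $I_r=(\alpha_r,L]$; if $r=0$, then $I_0=[-L,L]$. Let $\kappa_j(s,u)$ be the transition density across $I_j$ of a Brownian motion $\B$ that is killed if $\B(x)\le\h(x)$ for some $x\in I_j$. Let $\kappa_j(\dd s,u)$ be its distributional derivative in $s$. Define
\[
\Theta_j\psi(u):=\int\psi(s)\kappa_j(s,u)\,\dd s+\mu_j\int\psi(s-)\,\kappa_j(\dd s,u),\qquad \Theta:=\Theta_r\cdots\Theta_0 .
\]
Thus $\Theta$ is the killed heat flow with the operator $1-\mu_j\partial$ inserted at each $\alpha_j$, $j\le r$. Write $\Theta_j^\circ$ and $\Theta^\circ$ for the same operators without killing.

For functions $a,b$ put
\[
\hat a(x,s):=\int_{\GR}\frac{a(\eta)\,\e^{x\eta^2+s\eta}}{\prod_{j=1}^rp_{\mu_j}(\eta)}\db\eta,\qquad \hat b(x,s):=\int_{\GL}b(\xi)\,\e^{-x\xi^2-s\xi}\db\xi .
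\]
Set $a_0:=\hat a(-L,\cdot)$ and $b_0:=\hat b(L,\cdot)$. With $\mathbf t_-:=\sup\{x\le-L:\B(x)\le\h(x)\}$ and $\mathbf t_+:=\inf\{x\ge L:\B(x)\le\h(x)\}$, set
\[
a_-(s):=\E_{\B(-L)=s}\big[\hat a(\mathbf t_-,\B(\mathbf t_-))\1_{\mathbf t_->-\infty}\big],\qquad b_+(s):=\E_{\B(L)=s}\big[\hat b(\mathbf t_+,\B(\mathbf t_+))\1_{\mathbf t_+<\infty}\big].
\]
In the first expectation $\B$ runs backwards from $-L$.

\begin{defn}\label{def:chi}
With $\langle\psi,\phi\rangle:=\int_\R\psi\phi$, define
\begin{equation}\label{eq:chi}
\chi_\h[a,b]:=\langle(\Theta^\circ-\Theta)a_0,b_0\rangle+\langle\Theta a_-,b_0\rangle+\langle\Theta a_0,b_+\rangle-\langle\Theta a_-,b_+\rangle .
\end{equation}
\end{defn}

For $r=0$ and compactly supported $\h$, this is the characteristic function $\chi_\h(\eta,\xi)$ of \cite{LL} integrated against $a(\eta)b(\xi)$. We will apply it to analytic functions that satisfy, for some $j\ge r$ and $n\geq0$,
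\begin{equation}\label{eq:class}
|a(\eta)|\le|\eta|^n\sum_{i>j}|F_i(\eta)|^{-1}\quad(\Re\eta\ge2),\qquad |b(\xi)|\le|\xi|^n\sum_{i>j}|F_i(\xi)|\quad(\Re\xi\le-2).
\end{equation}

\begin{prop}\label{prop:bounds}
Let $\h\in\uc$.
\begin{enumerate}[(a)]
\item If $a,b$ satisfy \eqref{eq:class}, then \eqref{eq:chi} converges, does not depend on $L$, and is at most $C$ in modulus. If $\h_R$ equals $\h$ on $[-R,R]$ and $-\infty$ elsewhere, then $\chi_{\h_R}[a,b]\to\chi_\h[a,b]$ as $R\to\infty$.
\item The kernel $\mathrm K((\ell,i,s),(\ell',i',s'))$ and each of its derivatives in the spectral variables are bounded by $C\e^{-s-s'}$.
\end{enumerate}
The constants are uniform in $z,y$ and the spectral variables, for bounded $\beta$, and over all initial conditions below $\h$. They are also uniform under small changes of the positive times that preserve the order $\prec$.
\end{prop}

\begin{proof}
(a) Let $\|\psi\|_\gamma:=\sup_s\e^{-\gamma s}|\psi(s)|$. Write $\kappa_j(s,u)=\mathrm p(u-s)\vartheta(s,u)$, where $\mathrm p$ is the heat kernel and $\vartheta$ is the probability that a bridge survives. Let $x^+$ be the right endpoint of $I_j$, let $t(x)$ be the increasing affine map from $\overline{I_j}$ onto $[0,1]$, and let $\mathbf b$ be a Brownian bridge on $\overline{I_j}$ from $0$ to $0$. Then for almost every $s$,
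\begin{equation}\label{eq:S}
\vartheta(s,u)=\1_{u>\h(x^+)}\,\prob(S(u)<s),\qquad S(u):=\sup_{x\in I_j\setminus\{x^+\}}\frac{\h(x)-\mathbf b(x)-t(x)u}{1-t(x)} .
\end{equation}
Consequently
\begin{equation}\label{eq:ThetaS}
\Theta_j\psi(u)=\1_{u>\h(x^+)}\,\E\Big[\int_{S(u)}^\infty\psi(s)\,(\mathrm p-\mu_j\mathrm p')(u-s)\,\dd s+\mu_j\,\psi(S(u)-)\,\mathrm p(u-S(u))\Big],
\end{equation}
where the last term is $0$ if $S(u)=-\infty$. So $\Theta_j$ and $\Theta_j^\circ$ are bounded in each norm $\|\cdot\|_\gamma$, uniformly in $\h$. Since $S$ is monotone, $\Theta_0\psi$ has one-sided limits everywhere, and each $\Theta_j$ preserves this property. Thus $\Theta$ is well defined.

If $\|\psi\|_\gamma\le1$, then $|(\Theta_j^\circ-\Theta_j)\psi(u)|\le C\e^{-cu^2}$ for $u\ge0$. Indeed, the range $s\le u/2$ is controlled by the heat kernel, and the range $s>u/2$ by $\prob(S(u)>u/2)\le C\e^{-cu^2}$. By telescoping, $\Theta^\circ-\Theta$ is bounded from $\|\cdot\|_\gamma$ to $\|\cdot\|_{\gamma'}$ whenever $\gamma'\le\gamma$.

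For large $\gamma$, the bounds \eqref{eq:class} let us move the contours in $a_0$ and $b_0$ to the lines $\Re\eta=\gamma$ and $\Re\xi=-\gamma$. Hence $\|a_0\|_\gamma+\|b_0\|_\gamma\le C$ for each large $\gamma$. We claim next that for each $\gamma\in\R$,
\begin{equation}\label{eq:far}
|\hat a(x,u)|\le C\e^{\gamma u-c|x|^3}\qquad\text{if }x\le-L\text{ and }u\le\h(x).
\end{equation}
For bounded $x$, translate $\GR$ to the right of $\gamma$. For large $|x|$, translate its vertex to $c_1|x|$. On this contour $|\eta|\ge c_1|x|$ and $\Re\eta^2\ge0.3|\eta|^2$. Also $\Re\eta^3\le C_0c_1|x||\eta|^2$ with an absolute constant $C_0$, because $\Re\eta^3\le0$ once $|\arg\eta|\ge\pi/6$. Choose $c_1$ so small that $\tau_mC_0c_1/3\le0.1$. Since $u\le o(x^2)$, we get $|F_i(\eta)^{-1}\e^{x\eta^2+u\eta}|\le\e^{\gamma u-0.1|x||\eta|^2}$ for large $|x|$, which proves \eqref{eq:far}. The same bound holds for $\hat b$ when $x\ge L$, after deforming $\GL$ to $-\GR$.

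The process $\exp(\gamma\B(x)-\gamma^2|x|)$ is a positive martingale as $x$ moves outwards from $\pm L$. So \eqref{eq:far} gives $\|a_-\|_\gamma+\|b_+\|_\gamma\le C$ for every $\gamma\in\R$, and the contribution of $|\mathbf t_\pm|>R$ has norm at most $C\e^{-cR^3}$. In each pairing in \eqref{eq:chi}, one factor therefore has a finite norm $\|\cdot\|_\gamma$ for some large $\gamma$, and the other has finite norms $\|\cdot\|_{-\gamma\pm1}$. This proves the convergence, the bound, and the limit $R\to\infty$.

It now suffices to check independence of $L$ for compactly supported $\h$. Let $L'>L$ lie beyond the support. Let $H_\pm$ and $K_\pm$ be the free and killed heat flows across the two outer intervals between $\pm L$ and $\pm L'$. Then
\[
H_+\Theta^\circ H_--K_+\Theta K_-=H_+(\Theta^\circ-\Theta)H_-+H_+\Theta(H_--K_-)+(H_+-K_+)\Theta H_--(H_+-K_+)\Theta(H_--K_-).
\]
Apply both sides to $\hat a(-L',\cdot)$ and pair with $\hat b(L',\cdot)$. The left side gives \eqref{eq:chi} for $L'$. The processes $\hat a(x,\B(x))$ and $\hat b(x,\B(x))$ are martingales in the outward directions, so by optional stopping the right side gives \eqref{eq:chi} for $L$.

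(b) We show by downward induction on $j$ that $a^j_\sx,b^j_\sx$ satisfy \eqref{eq:class} up to a factor $C\e^{-s}$. For $i>j$ the ratios $F_j/F_i$ on $\GR$ and $F_i/F_j$ on $\GL$ are $O(\e^{-c|\zeta|^2})$. This includes the case $\tau_i=\tau_j$, because then $\alpha_i>\alpha_j$. Evaluate the first integral in \eqref{eq:rec} on whichever of $\GR$ and $\GR+2$ is at distance at least $1/2$ from $\eta$. It is then bounded by $C\e^{-s}$ times a power of $|\eta|$. If the pole at $\eta'=\eta$ is crossed, the residue adds $(1/(z_jg_j)-1)a^j_\sx(\eta)$, which obeys the required bound too. The argument for $b^j_\sx$ is the same. Derivatives in the spectral variables only bring in polynomially bounded factors, and $\Theta_j$ is affine in $\mu_j$. Now (b) follows from (a) and \eqref{eq:K}.
\end{proof}

By Hadamard's inequality, the Fredholm series converges and is a smooth function of the spectral variables.

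\subsection{Integration over the spectral variables}

For $\varphi\in C^\infty(\T)$ define the Riesz projections
\[
P_+\varphi(\mu):=\varphi(\mu)+\oint_\T\frac{\varphi(\lambda)-\varphi(\mu)}{\lambda-\mu}\db\lambda,\qquad P_-:=\mathrm I-P_+ .
\]
They are continuous on $C^\infty(\T)$. We have $P_+\varphi=\varphi$ if $\varphi$ is analytic inside $\T$, and $P_-\varphi=\varphi$ if $\varphi$ is analytic outside $\T$ and vanishes at infinity.

Add $m$ symbols to the circle: $\cX:=\T\sqcup\{*_1,\ldots,*_m\}$. We extend $p_\lambda$ and $\DD_{\h,\sigma}$ to variables in $\cX$ by reading each symbol as $0$. Let $\iota_j$ be the indicator function of $\T\cup\{*_j\}$. If $\sL_\ell\neq\emptyset$, let $j_0$ be its element with the largest value of $\sigma$. For a function $\varphi$ on $\cX$ put
\begin{equation}\label{eq:P}
\mathcal P^{\sL}_\ell\varphi(\mu):=\begin{cases}
P_+\varphi(\mu),&\mu\in\T,\\
\varphi(*_i),&\mu=*_i,\ i\in\sL_\ell\setminus\{j_0\},\\
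P_+\varphi(0)-\sum_{i\in\sL_\ell\setminus\{j_0\}}\varphi(*_i),&\mu=*_{j_0},\\
0,&\text{otherwise.}
\end{cases}
\end{equation}
Define $\mathcal P^\sR_\ell$ in the same way from $P_-$, the set $\sR_\ell$, and its element with the smallest value of $\sigma$. For a function of $\lambda^{(\ell)}$ and other variables, $\mathcal P_\ell$ denotes the following operation. Apply $\mathcal P_\ell^\sL$ in each $\lambda_j^{(\ell)}$ with $j\in\sL_\ell$ and $\mathcal P_\ell^\sR$ in each $\lambda^{(\ell)}_j$ with $j\in\sR_\ell$, keeping the other variables fixed. Then set $\lambda^{(\ell)}_j=\mu^{(\ell)}_j$ for all $j<\ell$.

\begin{defn}\label{def:T}
Put $\lambda^{(m+1)}:=(*_1,\ldots,*_m)$ and $\cT_\sigma:=\cT_m\cdots\cT_{r+1}\cT_r$, where
\[
\cT_r\varphi:=\sum_{\pi\in S_r}\sgn(\pi)\Big[\varphi\prod_{j=1}^r\iota_j(\mu_j^{(r)})\Big]_{\mu^{(r)}_j=\lambda^{(r+1)}_{\pi(j)},\ j\le r},
\]
and, for $\ell>r$,
\[
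\cT_\ell\varphi:=\sum_{\pi\in S_\ell}\frac{\sgn(\pi)}{|\sL_\ell|!\,|\sR_\ell|!}\Big[\iota_\ell(\mu^{(\ell)}_\ell)\,\mathcal P_\ell\varphi\Big]_{\mu^{(\ell)}_j=\lambda^{(\ell+1)}_{\pi(j)},\ j\le\ell}.
\]
\end{defn}

Thus $\cT_\sigma$ is a continuous linear functional on smooth functions of the spectral variables. All our limits will be taken with the following lemma.

\begin{lm}\label{lm:limit}
Suppose that \eqref{eq:main} holds for a sequence of models, with kernels $\mathrm K_n$ that obey Proposition \ref{prop:bounds}(b) uniformly in $n$ and converge pointwise to $\mathrm K$. If the heights and $\1_{E_\sigma}$ converge jointly in law, then \eqref{eq:main} holds for the limit, with kernel $\mathrm K$.
\end{lm}

\begin{proof}
By Hadamard's inequality, the determinants converge pointwise and each of their derivatives in the spectral variables stays bounded. So they converge in $C^\infty$. Hence the densities converge pointwise and are locally uniformly bounded in $\beta$. Integrate against a continuous function of compact support.
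\end{proof}

\section{Multipoint distribution formulas for TASEP with markers}\label{sec:tasep}

Consider TASEP with particles at $x_1>\cdots>x_N$. Put $e_i:=x_i+i$, $e_0:=+\infty$ and $e_{N+1}:=-\infty$. Particle $i$ is \emph{free} if $e_{i-1}>e_i$, and then $e_i$ increases by one at rate one. We say that the jump of $e_i$ from $n-1$ to $n$ \emph{fills the cell} $(i,n)$.

A \emph{marker} has a position $d\in\{0,\ldots,N\}$ with $e_d>e_{d+1}$. It is to the left of particle $i$ if $d\ge i$, and to the right otherwise. It moves only when particle $d+1$ closes the gap, and then it moves to $d+1$. Markers can merge but never cross. The rule has the following consequence, which we call \emph{inheritance}. A particle that is free both before and after a jump stays on the same side of each marker. A particle freed by a jump is on the side where the jumping particle was before that jump.

Fix distinct, initially unfilled cells $(k_\ell,n_\ell)$, $r<\ell\le m$, and let $T_\ell$ be the times at which they are filled. We start with markers at $d_1\ge\cdots\ge d_r$, and at time $T_\ell$ we create marker $\ell$ at $d_\ell=k_\ell$. Let $E^{\mathrm T}_\sigma$ be the event that $T_{r+1}<\cdots<T_m$ and that, just before each $T_\ell$, the set of markers to the left of particle $k_\ell$ is $\sL_\ell$. When the times are in this order, $E^{\mathrm T}_\sigma$ occurs for exactly one admissible $\sigma$, since markers do not cross.

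\subsection{The marked Bethe vector}

Fix $\delta\in(0,\frac12)$. We use two coordinates on the complex plane, related by $w=(\delta\zeta-1)/2$. Let $H$ be the $L^2$ space of the two circles $|w|=\frac14$ and $|w+1|=\frac14$. No $p_\lambda$ vanishes in the corresponding closed discs. Put $\rho_\lambda:=p_\lambda/(1-\lambda/\delta)$, a polynomial of degree at most one that equals $1$ at $w=0$. For a state with $\ell$ markers and $\lambda\in\cX^\ell$, define vectors in $\bigwedge^NH$ by
\[
\Psi(\lambda):=\psi_1\wedge\cdots\wedge\psi_N,\qquad \psi_i:=w^{-i}(1+w)^{e_i}\prod_{j:\,d_j<i}\rho_{\lambda_j},
\]
\begin{equation}\label{eq:Omega}
\Omega(\lambda):=\sum_{\pi\in S_\ell}\sgn(\pi)\prod_{j=1}^\ell\iota_j(\lambda_{\pi(j)})\ \Psi(\lambda_{\pi(1)},\ldots,\lambda_{\pi(\ell)}).
\end{equation}
In a term of this sum, call a marker \emph{active} if its variable lies in $\T$. Terms with two active markers at the same position cancel in pairs, by exchanging the two variables. For an operator $Z$ on $H$, write $Z^\wedge$ for the induced operator on $\bigwedge^NH$.

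\begin{lm}\label{lm:evol}
Moving the markers after a jump does not change $\Omega$. On a time interval of length $t$ in which no marker is created, $\E[\Omega_t]=(\e^{tw})^\wedge\Omega_0$.
\end{lm}

\begin{proof}
Suppose that particle $i$ has just closed a gap, and that the markers at $i-1$ have not yet moved. Terms in which two of these markers are active cancel both before and after the move. If exactly one is active, then $\psi_{i-1}=w\phi$ and $\psi_i=(1+cw)\phi$ for some function $\phi$ and number $c$. So $\psi_{i-1}\wedge\psi_i=\psi_{i-1}\wedge\phi$, which is the value after the move. This proves the first claim.

Now take a term whose active markers are at distinct positions, and replace one factor $\psi_i$ by $w\psi_i$. If $i$ is not free, then $w\psi_i=\psi_{i-1}$ and the result is zero. If $i$ is free, then $w\psi_i=(1+w)\psi_i-\psi_i$, and the result is the change caused by the jump of $i$. Hence the generator acts on $\Omega$ as the derivation induced by multiplication by $w$. The total jump rate is at most $N$, and $\|\Omega\|$ is at most exponential in the number of jumps. So we may sum the exponential series.
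\end{proof}

\subsection{Observing a jump}

Let $P$ be the bounded projection of $H$ onto the functions that are analytic outside the two discs and vanish at infinity, along the functions analytic in the discs. For a function whose only poles in the discs are at $w=0$ and $w=-1$, it gives the sum of the two principal parts. Let $\Res\phi$ be the integral of $\phi\,\dd\zeta/2\pi\ii$ over the two circles.

Fix $\ell>r$ and drop it from the notation where possible. Define
\begin{equation}\label{eq:Z}
Z\phi:=U(\mathrm I-P)(\phi/U)+z\,\widetilde V\,P(W\phi)+y\,V\Res(W\phi).
\end{equation}
Thus $Z-\mathrm I$ has the kernel $G$ of \eqref{eq:G}, with the first argument outside the circles. With $\mathsf f:=w^k(1+w)^{-n}$, put
\[
\mathsf J:=\frac\delta2\,g(1/\delta)^{k-N}\,[z^{N-k}y]\,(\mathsf f^{-1}Z\,\mathsf f)^\wedge .
\]
Note that $\zeta=1/\delta$ is the point $w=0$. Call a state \emph{ready} if particle $k$ is free and $e_k=n-1$.

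\begin{lm}\label{lm:key}
Consider a state with markers at distinct positions. Give each marker a different one of the variables $\lambda_j$, $j<\ell$, and let $\Psi$ be the corresponding vector. For the unused indices $j<\ell$, put $\lambda_j=\mu_j=0$. In $\mathsf J\Psi$, apply $P_+$ in each used $\lambda_j$ with $j\in\sL$ and $P_-$ in each used $\lambda_j$ with $j\in\sR$. Then set $\lambda_j=\mu_j\in\T$.

The result is zero unless the state is ready and the markers with variables from $\sL$ are exactly those to the left of particle $k$. In that case it is the vector $\Psi$ after the jump of particle $k$. In this vector the old markers are at their old positions with variables $\mu_j$, and a new marker is at $k$ with variable $\mu_\ell$.
\end{lm}

\begin{proof}
Replace $\psi_i$ by $\mathsf f\psi_i$ and $e_i$ by $e_i-n$. Then $\psi_i$ is $w^{k-i}(1+w)^{e_i}$ times marker factors, and the state is ready if and only if $e_k=-1$ and $e_{k-1}\ge0$. We refer to the three terms of \eqref{eq:Z} as types I, II and III. Then $Y:=\mathsf J\Psi$ is a sum over all ways to apply type I to $k-1$ of the $\psi_i$, type II to $N-k$ of them, and type III to one.

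If $e_k\ge0$, then $\psi_1,\ldots,\psi_k$ are polynomials, so types II and III annihilate them and $Y=0$. Assume from now on that $e_k\le-1$.

Let $\lambda$ be the variable of one marker, at position $d$. Then $Y$ is a rational function of $\lambda$. Its only possible poles are $\lambda=\delta$ and $\lambda=-\delta$, where $p_\lambda$ vanishes at $w=0$ and at $w=-1$ respectively. The first lies inside $\T$ and the second outside. Also $Y=O(1/\lambda)$ at infinity, since types II and III contribute $N-k+1$ factors $1/p_\lambda$, while the prefactor is of order $\lambda^{N-k}$. Therefore
\begin{equation}\label{eq:dich}
\begin{aligned}
\text{no pole at }\delta\quad&\Longrightarrow\quad P_+Y=Y,\ \ P_-Y=0,\\
\text{no pole at }-\delta\quad&\Longrightarrow\quad P_+Y=0,\ \ P_-Y=Y.
\end{aligned}
\end{equation}

\emph{Step 1: if $d\ge k$, there is no pole at $\delta$.} Put $\varkappa:=1-\lambda/\delta$. We replace the factors $\psi_i$ by new ones $\widetilde\psi_i$. For $i\le k$ let $\widetilde\psi_i:=\psi_i$, and for $i>d$ let $\widetilde\psi_i:=\varkappa\psi_i$. For $k<i\le d$, let $\widetilde\psi_i$ be the linear combination of $\psi_{k+1},\ldots,\psi_i$ that has the same principal part at $w=0$ as $p_\lambda w^{k-i}$. This exists because $\psi_i=w^{k-i}(1+O(w))$, and its coefficient of $\psi_i$ is $\varkappa$. Hence $\Psi=\varkappa^{k-N}\,\widetilde\psi_1\wedge\cdots\wedge\widetilde\psi_N$, and the power of $\varkappa$ is cancelled by $g(1/\delta)^{k-N}$.

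Each $\widetilde\psi_i$ is a polynomial in $\lambda$. The principal part of $\widetilde\psi_i/p_\lambda$ at $w=0$ does not depend on $\lambda$, and its principal part at $w=-1$ is regular at $\lambda=\delta$. In \eqref{eq:Z}, the factor $1/p_\lambda$ enters only through such principal parts. So $Y$ is regular at $\delta$.

By \eqref{eq:dich}, we may now assume that every marker with a variable from $\sR$ has position less than $k$. Then for $i\ge k$ the function $\psi_i/U$ has poles only at $w=0,-1$, and its degree at infinity is at most
\begin{equation}\label{eq:deg}
k-i+e_i+\#\{\text{markers with a variable from }\sL\text{ and position less than }i\}.
\end{equation}
If this number is negative, type I annihilates $\psi_i$.

\emph{Step 2: markers with a variable from $\sL$.} Take the one with the smallest position $d$, and suppose that $d<k$. We claim that there is no pole at $-\delta$ in its variable. The $\psi_i$ with $i>d$ contain the factor $p_\lambda$. So such a pole can only come from applying type II or III to some $\psi_i$ with $i\le d$ and $e_i<0$. If $e_d\ge0$, there is no such $\psi_i$.

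Suppose that $e_d<0$. The sequence $e_i$ drops strictly at each marker, so \eqref{eq:deg} is at most $e_d<0$ for all $i\ge k$. These $N-k+1$ factors then use up all applications of types II and III, and the claim follows again. By \eqref{eq:dich}, the result is zero.

\emph{Step 3: the remaining case.} Now the markers with variables from $\sL$ are exactly those with position at least $k$. By Step 1, their projections act trivially, and we set $\lambda_j=\mu_j$ for $j\in\sL$. Then $W=1/U$. For $i\ge k$, the degree \eqref{eq:deg} is at most $e_k+k-i$. If $e_k\le-2$, then types I and III both annihilate $\psi_k,\ldots,\psi_N$, and so $Y=0$.

Let $e_k=-1$. A marker at $d<k$ has $e_d>e_{d+1}\ge-1$. So the $\psi_i$ that do not contain its factor have no pole at $w=-1$, and $Y$ has no pole at $-\delta$ in its variable. By \eqref{eq:dich} we may set $\lambda_j=\mu_j$ for $j\in\sR$ as well, so that $V=U$.

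By the degree bound, type III must act on $\psi_k$ and type II on the $\psi_i$ with $i>k$. Together with the prefactor, type II multiplies each of the latter by $\rho_{\mu_\ell}$. The function $\psi_k$ is a constant multiple of $U/(1+w)$, so $\delta/2$ times type III sends it to $(1+w)\psi_k$. If $e_{k-1}=-1$, then $\psi_{k-1}=w\psi_k$. Type I sends this function to $(1+w)\psi_k$ too, and the wedge product vanishes. If $e_{k-1}\ge0$, type I fixes $\psi_1,\ldots,\psi_{k-1}$, and we obtain the stated vector.
\end{proof}

\begin{prop}\label{prop:obs}
Consider a state with markers $1,\ldots,\ell-1$, weakly ordered from left to right according to $\sigma$. If the state is ready and the set of markers to the left of particle $k$ is $\sL$, then
\[
\cT_\ell\big[\mathsf J\,\Omega(\lambda^{(\ell)})\big]=\Omega^+(\lambda^{(\ell+1)}),
\]
where $\Omega^+$ belongs to the state after the jump and the creation of marker $\ell$. Otherwise the left side is zero.
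\end{prop}

\begin{proof}
Let $\sL^*$ be the set of markers to the left of particle $k$. Expand $\mathcal P_\ell[\mathsf J\Omega]$ using \eqref{eq:P} and \eqref{eq:Omega}, and apply Lemma \ref{lm:key} to the active markers in each term. The lemma excludes terms with two active markers at one position. Those terms cancel in pairs, and so do the values that the lemma would assign to them. We may therefore use its conclusion for all terms.

So we get zero unless the state is ready. For a ready state we get a signed sum, over all assignments of $\mu_1,\ldots,\mu_{\ell-1}$ to the markers, of the vectors $\Psi$ after the jump. If marker $j$ receives a variable $\mu$ whose index is in $\sL$, it carries the weight
\[
u_j(\mu)=\begin{cases}
\1_{j\in\sL^*},&\mu\in\T,\\
\1_{j=i},&\mu=*_i,\ i\in\sL\setminus\{j_0\},\\
\1_{j\in\sL^*}-\1_{j\in\sL\setminus\{j_0\}},&\mu=*_{j_0},\\
0,&\text{otherwise.}
\end{cases}
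\]
The weight for an index in $\sR$ is the mirror image.

Both $\sL$ and $\sL^*$ are initial segments for the order $\sigma$. If $\sL^*\subsetneq\sL$, then $u_j\equiv0$ for the $|\sR|+1$ markers $j\in\sR\cup\{j_0\}$. One of them must receive a variable from $\sL$, so every term vanishes. The case $\sL^*\supsetneq\sL$ is symmetric.

If $\sL^*=\sL$, then $u_j=\1_{j\in\sL}\,\iota_j$, and likewise for $\sR$. After multiplication by $\iota_\ell(\mu_\ell)$, we obtain the terms of \eqref{eq:Omega} for which $\pi$ preserves $\sL$, $\sR$ and $\{\ell\}$. The normalized sum over $S_\ell$ in $\cT_\ell$ completes the antisymmetrization. By Lemma \ref{lm:evol}, it does not matter that the old markers have not yet been moved.
\end{proof}

\subsection{The joint density of the jump times}

For $0<t_{r+1}<\cdots<t_m$ define
\[
F^\delta_\ell(\zeta):=(1-\delta\zeta)^{k_\ell}(1+\delta\zeta)^{-n_\ell}\e^{t_\ell\delta\zeta/2},\qquad \mathsf Z_\ell:=(F^\delta_\ell)^{-1}Z_\ell F^\delta_\ell .
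\]
The function $F^\delta_\ell$ is a constant multiple of $\mathsf f_\ell\,\e^{t_\ell w}$. Let $\psi_i$ be the factors of $\Psi(\mu^{(r)})$ for the initial state.

\begin{prop}\label{prop:tasep}
On $E_\sigma^{\mathrm T}$, the times $(T_\ell)$ have the joint density
\begin{equation}\label{eq:tasep}
\Big(\frac\delta2\Big)^{m-r}\cT_\sigma\left[\prod_{\ell=r+1}^m\Big(g_\ell(1/\delta)^{k_\ell-N}[z_\ell^{N-k_\ell}y_\ell]\Big)\det\left[\oint_{|w|=\frac14}w^{j-1}\,\mathsf Z_m\cdots\mathsf Z_{r+1}\psi_i\,\db w\right]_{i,j=1}^N\right].
\end{equation}
\end{prop}

\begin{proof}
Let $\nu_r$ be the point mass at the initial state, and put $t_r:=0$. Obtain $\nu_\ell$ from $\nu_{\ell-1}$ in three steps. Run the chain for time $t_\ell-t_{\ell-1}$. Keep only the states that are ready for the $\ell$-th cell and whose set of markers to the left of $k_\ell$ is $\sL_\ell$. Then perform the jump and create the marker. Since jumps have rate one, the required density is the total mass of $\nu_m$.

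Put $\overline\Omega_\ell:=(\e^{-t_\ell w})^\wedge\int\Omega\,\dd\nu_\ell$. Then $\overline\Omega_r=\cT_r\Psi(\mu^{(r)})$. Lemma \ref{lm:evol} and Proposition \ref{prop:obs} give
\[
\overline\Omega_\ell=\cT_\ell\big[(\e^{-t_\ell w})^\wedge\,\mathsf J_\ell\,(\e^{t_\ell w})^\wedge\,\overline\Omega_{\ell-1}\big].
\]
Expectations commute with $\cT_\ell$, because the derivatives of $\Omega$ in the spectral variables are also at most exponential in the number of jumps. Finally, $\Omega(*_1,\ldots,*_m)$ is the vector $\Psi$ without marker factors. By triangularity, the linear functional $\phi_1\wedge\cdots\wedge\phi_N\mapsto\det[\oint_{|w|=1/4}w^{j-1}\phi_i\,\dd w/2\pi\ii]$ equals $1$ on $(\e^{-t_mw})^\wedge\Psi$ for every state. Applying it to $\overline\Omega_m$ gives \eqref{eq:tasep}.
\end{proof}

\section{Convergence of the TASEP formula}\label{sec:conv}

We use the following known facts, along with the continuity, metric composition and independent increments of $\cL$.
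\begin{enumerate}[(F1)]
\item For each $T$ there is a random $C<\infty$ such that $|\cL(x,s;x',t)+(x-x')^2/(t-s)|\le C(1+|x|+|x'|)$ for all $x,x'$ and $0\le s<t\le T$. The geodesic between two fixed points is almost surely unique. See \cite[Corollary 10.7 and Theorem 12.1]{DOV}.
\item On compact intervals, the increments of $x\mapsto\cL(x,\tau;q_\ell)$ for $\tau<\tau_\ell$, and of $\he(\cdot,\tau)$ for $\h\in\uc$ and $\tau>0$, are absolutely continuous with respect to Brownian motion \cite{CH,SV}.
\item Consider last passage percolation with exponential weights of mean one, and identify $(\alpha,\tau)$ with the cell $(\lfloor\frac12\delta^{-3}\tau-\delta^{-2}\alpha\rfloor,\lfloor\frac12\delta^{-3}\tau+\delta^{-2}\alpha\rfloor)$. Subtract $2\delta^{-3}(\tau'-\tau)$ from the passage time between $(\alpha,\tau)$ and $(\alpha',\tau')$, and multiply by $\delta/2$. Along any sequence $\delta\to0$, there is a coupling in which the result converges to $\cL$ almost surely, uniformly on compact sets. Geodesics with converging endpoints converge in the Hausdorff metric whenever the limiting geodesic is unique. See \cite[Theorems 1.7 and 1.8, and the remark there on the choice of direction]{DV}.
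\end{enumerate}

\begin{lm}\label{lm:unique}
For $\h\in\uc$ and fixed $\tau<\tau_\ell$, the maximizer in \eqref{eq:gamma} exists and is almost surely unique. If $\tau>0$, its law has no atoms.
\end{lm}

\begin{proof}
By (F1), $\he(x,\tau)\le o(x^2)$, which gives existence. The two summands in \eqref{eq:gamma} are independent. By (F2) we may replace the second one, on a compact interval, by a Brownian motion. Finite maxima over two disjoint closed intervals then differ almost surely, because of the Gaussian increment between the intervals. Taking rational endpoints gives uniqueness. If $\tau>0$, we may replace both summands by Brownian motions. Their sum almost surely has no local maximum at a given point.
\end{proof}

\subsection{Finitely many narrow wedges and $1:2:3$ rescaling}

In the rest of this section, $\tau_{r+1}<\cdots<\tau_m$, and $\h$ is finite only at $\omega_1>\cdots>\omega_M$, where it takes the values $\theta_1,\ldots,\theta_M$. Let $(k_\ell,n_\ell)$ be the cell that (F3) attaches to $q_\ell$, and put
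\[
t_\ell:=2\delta^{-3}\tau_\ell+2\delta^{-1}\beta_\ell,\qquad i_\nu:=\lfloor-\delta^{-2}\omega_\nu-\tfrac12\delta^{-1}\theta_\nu\rfloor,\qquad c_\nu:=\lfloor\delta^{-2}\omega_\nu-\tfrac12\delta^{-1}\theta_\nu\rfloor .
\]
We label the particles $i_1,\ldots,N$ with $N\ge\max_\ell k_\ell$. Initially $e_i=c_\nu-1$ for $i_\nu\le i<i_{\nu+1}$, where $i_{M+1}:=N+1$. Marker $j\le r$ starts to the left of the clusters with $\omega_\nu>\alpha_j$ and to the right of the others. Put
\[
f^\delta_\nu(\zeta):=(1-\delta\zeta)^{1-i_\nu}(1+\delta\zeta)^{c_\nu-1}\prod_{j\le r:\ \alpha_j\ge\omega_\nu}p_{\mu_j^{(r)}}(\zeta).
\]
Relabelling the particles from $1$ multiplies all the $f_\nu^\delta$ and $1/F^\delta_\ell$ by a common function, which cancels from the kernel below. So we may use either labelling.

\begin{lm}\label{lm:law}
As $\delta\to0$, the variables $\frac\delta2(T_\ell-2\delta^{-3}\tau_\ell)$ and $\1_{E^{\mathrm T}_\sigma}$ converge jointly in law to $\he(q_\ell)$ and $\1_{E_\sigma}$.
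\end{lm}

\begin{proof}
The time $T_\ell$ is the largest of the last passage times from the cells $(i_\nu,c_\nu)$ to $(k_\ell,n_\ell)$. In the coupling of (F3), the rescaled times therefore converge to $\he(q_\ell)$, and $T_{r+1}<\cdots<T_m$ for small $\delta$. By Lemma \ref{lm:unique}, the optimal $\nu$ is eventually the limiting one, and the discrete geodesic converges to $\gamma_\ell$.

Each cell of a discrete geodesic becomes available when the previous cell is filled. By inheritance, marker $j\le r$ is to the left of $k_\ell$ just before $T_\ell$ exactly when the optimal $\omega_\nu$ exceeds $\alpha_j$. For $r<j<\ell$, the side is that of the first cell of the geodesic that is unfilled just after $T_j$. This cell lies in $\{i\le k_j,\ n>n_j\}$ if marker $j$ is to its left, and in $\{i>k_j,\ n\le n_j\}$ otherwise. A monotone path that crosses the line $i+n=k_j+n_j$ with $n<n_j$ avoids the first set. One that crosses it with $n>n_j$ avoids the second. Since $\gamma_\ell(\tau_j)\ne\alpha_j$ almost surely, the two indicators agree for small $\delta$.
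\end{proof}

\subsection{From a finite determinant to a Fredholm determinant}

Define
\begin{equation}\label{eq:chid}
\chi^\delta(\eta,\xi):=\sum_{n=1}^M(-1)^{n-1}\sum_{\nu_1<\cdots<\nu_n}\int\prod_{i=1}^n\frac{f^\delta_{\nu_i}(\zeta_{i-1})}{f^\delta_{\nu_i}(\zeta_i)\,(\zeta_i-\zeta_{i-1})}\prod_{i=1}^{n-1}\db{\zeta_i},
\end{equation}
where $\zeta_0=\xi$, $\zeta_n=\eta$, and the integrals run over vertical lines with $-1<\Re\zeta_1<\cdots<\Re\zeta_{n-1}<1$. Let $\mathrm K^\delta$ be the kernel \eqref{eq:K} with $F_\ell$ replaced by $F^\delta_\ell$ everywhere, and with $\chi_\h[a,b]$ replaced by $\int_{\GL}\db\xi\int_{\GR}\db\eta\,b(\xi)\chi^\delta(\eta,\xi)a(\eta)$.

\begin{prop}\label{prop:fred}
For small $\delta$, the determinant in \eqref{eq:tasep} equals $\det(\mathrm I+\mathrm K^\delta)\prod_\ell(z_\ell g_\ell(1/\delta))^{N-k_\ell}$. Hence, for $\beta$ in a given bounded set and small $\delta$, the density on $E^{\mathrm T}_\sigma$ of the rescaled times is \eqref{eq:main} with kernel $\mathrm K^\delta$.
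\end{prop}

\begin{proof}
Label the particles from $1$. Let $\mathcal O$ be the space of holomorphic germs at $w=0$, and let $\mathcal V:=w^{-N}\mathcal O/\mathcal O$. Record a function by the class $v\in\mathcal V$ of its germ at $0$ and by its germ $u$ at $-1$. Then $\mathsf Z_\ell(v,u)=(\mathsf A_\ell v+\mathsf B_\ell u,\ \mathsf C_\ell v+\mathsf D_\ell u)$ for linear maps $\mathsf A_\ell,\mathsf B_\ell,\mathsf C_\ell,\mathsf D_\ell$.

\emph{The initial state.} The classes of $\psi_1,\ldots,\psi_N$ form a unitriangular basis of $\mathcal V$. So their span is a graph $\{(v,\mathrm{ch}\,v)\}$. The determinant in \eqref{eq:tasep} is $\det\mathsf M$, where $\mathsf Mv$ is the first component of $\mathsf Z_m\cdots\mathsf Z_{r+1}(v,\mathrm{ch}\,v)$.

Let $P_0$ denote the principal part at $0$, and put $\mathsf E_\nu:=f^\delta_\nu P_0(f_\nu^\delta)^{-1}$. If $\phi$ has a pole of order less than $i_{\nu+1}$, then $\mathsf E_\nu\phi$ is a combination of the $\psi_i$ in cluster $\nu$, and $\phi-\mathsf E_\nu\phi$ has a pole of order less than $i_\nu$. So the element of the span with the same principal part as $\phi$ is
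\[
\sum_\nu\mathsf E_\nu(\mathrm I-\mathsf E_{\nu+1})\cdots(\mathrm I-\mathsf E_M)\phi=\sum_n(-1)^{n-1}\sum_{\nu_1<\cdots<\nu_n}\mathsf E_{\nu_1}\cdots\mathsf E_{\nu_n}\phi .
\]
Write each $P_0$ as a Cauchy integral. The intermediate circles can be opened to vertical lines, since their integrands are rational and decay at infinity. This shows that $\mathrm{ch}$ has the kernel \eqref{eq:chid}, with $\eta$ running clockwise around $w=0$.

\emph{The blocks.} Let $G^0$ and $G^{-1}$ be the integral operators with kernel $G_\ell$ over the circles around $w=0$ and $w=-1$. Up to conjugation by $F^\delta_\ell$, we have $\mathsf A_\ell=\mathrm I+G^0$, $\mathsf B_\ell=G^{-1}$, $\mathsf C_\ell=G^0$ and $\mathsf D_\ell=\mathrm I+G^{-1}$. By \eqref{eq:Z}, $G^0$ annihilates $\mathcal O$, and $\phi+G^0\phi\equiv z_\ell g_\ell\phi$ modulo $\mathcal O$. The range of $G^{-1}$ is holomorphic at $0$. It follows that
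\[
\det\mathsf A_\ell=(z_\ell g_\ell(1/\delta))^{N-k_\ell},\qquad \mathsf A_\ell\mathsf B_\ell=\mathsf B_\ell,\qquad \mathsf C_\ell\mathsf B_\ell=0 .
\]
Up to the same conjugation, we also get $\mathsf A_\ell^{-1}=\mathrm I-G^0(z_\ell g_\ell)^{-1}$ and $\mathsf C_\ell\mathsf A_\ell^{-1}=G^0(z_\ell g_\ell)^{-1}$.

\emph{The determinant.} Given $\mathbf v=(v_r,\ldots,v_{m-1})\in\mathcal V^{m-r}$, put $v_m:=0$ and $u_r:=\mathrm{ch}\,v_r$, and define
\[
u_\ell:=\mathsf D_\ell u_{\ell-1}+\mathsf C_\ell\mathsf A_\ell^{-1}v_\ell,\qquad(\mathsf T\mathbf v)_\ell:=v_{\ell-1}-\mathsf A_\ell^{-1}v_\ell+\mathsf B_\ell u_{\ell-1},\qquad r<\ell\le m .
\]
Multiplying row $\ell$ by $\mathsf A_\ell$ turns it into $\mathsf A_\ell v_{\ell-1}+\mathsf B_\ell u_{\ell-1}-v_\ell$. The rows $\ell<m$ vanish exactly when $(v_\ell,u_\ell)=\mathsf Z_\ell(v_{\ell-1},u_{\ell-1})$ for these $\ell$, and the last row is then $\mathsf Mv_r$. Eliminating $v_{r+1},\ldots,v_{m-1}$ gives $\det\mathsf M=\det\mathsf T\prod_\ell\det\mathsf A_\ell$.

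Let $\mathsf T_0$ be $\mathsf T$ without the terms $\mathsf B_\ell u_{\ell-1}$. It is unitriangular. By \eqref{eq:factor}, $\mathsf T=\mathsf T_0+\mathbf a\mathbf b$, where
\[
(\mathbf b\mathbf v)(\sx):=\oint F_\ell^\delta\,\mathsf b_\sx\,u_{\ell-1}\db\xi,\qquad \sx=(\ell,i,s),
\]
with the integral taken around $w=-1$, and where $\mathbf a:L^2(\mathsf S)\to\mathcal V^{m-r}$ has the kernel $\mathsf a_\sx/F_\ell^\delta$ in row $\ell$. Hence $\det\mathsf T=\det(\mathrm I+\mathbf b\mathsf T_0^{-1}\mathbf a)$, the determinant of a finite rank perturbation of the identity on $L^2(\mathsf S)$.

To identify its kernel, open the circle around $w=-1$ to $\GL$ and the clockwise circle around $w=0$ to $\GR$. This is allowed because the integrands are sums of rational functions times exponentials, and the exponentials decay since $0<t_{r+1}<\cdots<t_m$. The first line of \eqref{eq:rec} is then $a^{j-1}=\mathsf A_j^{-1}a^j$. So the column $\sx'$ of $\mathsf T_0^{-1}\mathbf a$ is $v_j=a^j_{\sx'}$. The second line of \eqref{eq:rec} is the transpose of $\mathsf D_j$. Substituting
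\[
u_{\ell-1}=\mathsf D_{\ell-1}\cdots\mathsf D_{r+1}\,\mathrm{ch}\,v_r+\sum_{r<j<\ell}\mathsf D_{\ell-1}\cdots\mathsf D_{j+1}\,\mathsf C_j\mathsf A_j^{-1}v_j
\]
into $\mathbf b\mathbf v$ gives $\mathrm K^\delta$. The minus sign in \eqref{eq:K} comes from the orientation of $\GR$. The last claim follows from Proposition \ref{prop:tasep} and $\dd t_\ell=2\delta^{-1}\dd\beta_\ell$.
\end{proof}

\subsection{Convergence of the kernel}

\begin{prop}\label{prop:kernel}
As $\delta\to0$, the kernels $\mathrm K^\delta$ obey Proposition \ref{prop:bounds}(b) uniformly and converge pointwise to $\mathrm K$.
\end{prop}

\begin{proof}
All integrals in \eqref{eq:rec} and \eqref{eq:K} can be placed on fixed, nested translates $\GR+n$ and $\GL-n$ with $0\le n\le m$. The denominators then stay away from zero. With $\Phi(x):=x+\frac12\log\frac{1-x}{1+x}$, we have
\[
\log F_\ell^\delta(\zeta)=\delta^{-3}\tau_\ell\Phi(\delta\zeta)-\delta^{-2}\alpha_\ell\log(1-\delta^2\zeta^2)+\beta_\ell\zeta+O\big(|\log(1-\delta\zeta)|+|\log(1+\delta\zeta)|\big).
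\]
So $F^\delta_\ell\to F_\ell$ pointwise. Likewise $f_\nu^\delta\to f_\nu:=\e^{-\theta_\nu\zeta-\omega_\nu\zeta^2}\prod_{j\le r:\,\alpha_j\ge\omega_\nu}p_{\mu_j^{(r)}}$.

On the ray $x=\varrho\e^{\ii\varphi}$,
\[
\frac{\dd}{\dd\varrho}\Re\Phi(x)=\frac{\varrho^2(\varrho^2\cos\varphi-\cos3\varphi)}{|1-x^2|^2}.
\]
For $|\varphi|\in\{\pi/5,\pi/3\}$ this gives $\Re\Phi(x)\ge c\min(\varrho^3,\varrho)$. Since $\Phi$ is odd, $-\Re\Phi$ obeys the same bound for $|\varphi|=2\pi/3$. Put $|\zeta|_\delta:=\min(|\zeta|,\delta^{-1})$. A bounded translation of these rays changes $\delta^{-3}\Phi(\delta\zeta)$ by $O(|\zeta|_\delta^2)$. On our contours, the other terms of $\log|F_\ell^\delta|$, as well as $\log|f^\delta_\nu|$, are $O(|\zeta||\zeta|_\delta)$. It follows that for $i>j$ and small $\delta$,
\[
|F^\delta_j/F^\delta_i|+|F_i^\delta f_\nu^\delta|^{-1}\le C\e^{-c|\eta|}\ \text{ on }\GR+n,\qquad |F^\delta_i/F^\delta_j|+|F_i^\delta f_\nu^\delta|\le C\e^{-c|\xi|}\ \text{ on }\GL-n,
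\]
where the bounds involving $f^\delta_\nu$ hold for every $i>r$.

On the vertical lines in \eqref{eq:chid} we have $|1-\delta^2\zeta^2|\ge(1-C\delta^2)(1+\delta^2|\zeta|^2)$ and $|1-\delta\zeta|/|1+\delta\zeta|=1+O(\delta)$. So for $\nu'>\nu$,
\[
|f^\delta_{\nu'}/f^\delta_\nu|\le C(1+|\zeta|)^r(1+\delta^2|\zeta|^2)^{-c\delta^{-2}} .
\]
For small $\delta$ this decays uniformly faster than any given power. All remaining factors, and their derivatives in the spectral variables, are polynomially bounded. The dependence on $s$ and $s'$ gives the factor $\e^{-s-s'}$. This proves the uniform bound. By dominated convergence, $\mathrm K^\delta$ tends to \eqref{eq:K} with $\chi_\h[a,b]$ replaced by the integral of $b\,\chi^0a$, where $\chi^0$ is \eqref{eq:chid} with $f_\nu$ in place of $f^\delta_\nu$.

It remains to see that this integral is $\chi_\h[a,b]$. Take $L>\max|\omega_\nu|$, so that $a_-=b_+=0$. Killing at $\omega_\nu$ is multiplication by $1-\1_{s\le\theta_\nu}$. So $\Theta^\circ-\Theta$ is the sum over $\nu_1<\cdots<\nu_n$ of $(-1)^{n-1}$ times the free flow with the indicators $\1_{s\le\theta_{\nu_i}}$ inserted. On an exponential $\e^{s\zeta}$, the heat flow over a distance $x$ acts as $\e^{x\zeta^2}$, and $1-\mu\partial$ acts as $p_\mu(\zeta)$. Moreover
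\[
\1_{s<\theta}\,\e^{(s-\theta)\zeta'}=\int\frac{\e^{(s-\theta)\zeta}}{\zeta'-\zeta}\db\zeta
\]
over a vertical line to the left of $\zeta'$. Apply these rules from left to right to the integrand of $a_0$, and pair the result with the integrand of $b_0$. This gives the corresponding term of $\chi^0$. The integrals over $s$ converge absolutely and are $O(\e^{C(|\xi|^2+|\eta|^2)})$, so the cubic decay of $a$ and $b$ justifies Fubini's theorem.
\end{proof}

Lemmas \ref{lm:limit} and \ref{lm:law} and Propositions \ref{prop:fred} and \ref{prop:kernel} prove Theorem \ref{thm:main} for finitely many narrow wedges and distinct positive times.

\section{From multiple narrow wedges to general initial conditions}\label{sec:general}

\subsection{Stability of the geodesics}

We approximate $\h$ from below, and the points by nearby points, all in the same directed landscape.

\begin{lm}\label{lm:stable}
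Let $\h^n\le\h$ be in $\uc$. Let $q_\ell^n=(\alpha_\ell,\tau_\ell^n)\to q_\ell$ be ordered by $\prec$, with $\tau_\ell^n=0$ for $\ell\le r$. Suppose that $\he^n(q^n_\ell)\to\he(q_\ell)$ almost surely for $\ell>r$. Then $\gamma^n_\ell(\tau_j^n)\to\gamma_\ell(\tau_j)$ almost surely for all $j<\ell$. If $j>r$, the inequality $\gamma_\ell^n(\tau_j^n)>\alpha_j$ is eventually equivalent to $\gamma_\ell(\tau_j)>\alpha_j$.
\end{lm}

\begin{proof}
By (F1), the maximizers are bounded. Suppose that $\tau_j<\tau_\ell$. Since $\he^n\le\he$ and the maximal values converge, upper semicontinuity shows that every limit point maximizes \eqref{eq:gamma}. By Lemma \ref{lm:unique} it equals $\gamma_\ell(\tau_j)$, which differs from $\alpha_j$ when $j>r$. If $\tau_j=\tau_\ell$, the parabola in (F1) forces $\gamma^n_\ell(\tau^n_j)\to\alpha_\ell>\alpha_j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

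We apply Lemma \ref{lm:limit} in three steps. In each step the indicators of $E_\sigma$ are almost surely eventually equal to their limits, so the first assertion of the theorem is preserved too. By Lemma \ref{lm:stable}, only the inequalities at time zero need to be checked.

\emph{Equal times.} Let $\h$ consist of finitely many narrow wedges, and put $\tau_\ell^n:=\tau_\ell+\ell/n$ for $\ell>r$. The heights converge by continuity. The starting points lie in a finite set, so they are eventually constant. The kernels converge by dominated convergence, with the bounds from the proof of Proposition \ref{prop:bounds}.

\emph{Compact support.} Choose $L$ beyond the support, so that $a_-=b_+=0$. We show by induction on $j=0,\ldots,r+1$ that the theorem holds whenever $\h$ is finite at only finitely many points of $I_j\cup\cdots\cup I_r$. The case $j=0$ is known, and the case $j=r+1$ is the claim.

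Let $\h$ satisfy the condition for $j+1$. Choose finite sets $D_n$ increasing to a set $D\subset I_j$ that contains the right endpoint $x^+$ of $I_j$, and such that the finite part of the graph of $\h$ over $D$ is dense in that over $I_j$. Let $\h^n$ equal $\h-1/n$ on $D_n$, $-\infty$ on $I_j\setminus D_n$, and $\h$ outside $I_j$. Then $\h^n$ is upper semicontinuous and satisfies the condition for $j$. The heights converge, because $\cL$ is continuous.

If $\gamma_\ell(0)\notin I_j$, this starting point is unchanged. If $\gamma_\ell(0)\in I_j$, then $\gamma_\ell^n(0)\in I_j$ eventually. Indeed, $I_j$ is open on the left for $j\geq1$, and only finitely many points of the support lie to its right.

For the kernels, the variable in \eqref{eq:S} satisfies $S^n(u)\uparrow S(u)$ and $S^n(u)\le S(u)-1/n$. By \eqref{eq:ThetaS}, $\Theta_j^n\psi(u)\to\Theta_j\psi(u)$ for $u\ne\h(x^+)$, where $\psi=\Theta_{j-1}\cdots\Theta_0a_0$. For $i>j$, the operator $\Theta_i$ involves finitely many wedges, so $\kappa_i(\dd s,u)$ is absolutely continuous. Thus $\Theta^na_0\to\Theta a_0$ almost everywhere. The uniform weighted bounds in the proof of Proposition \ref{prop:bounds} now give $\chi_{\h^n}[a,b]\to\chi_\h[a,b]$. This completes the induction.

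\emph{General initial conditions.} For $\h\in\uc$, use the truncations $\h_R$. Almost surely, the heights and the starting points do not depend on $R$ once $R$ is large. The kernels converge by Proposition \ref{prop:bounds}(a). \qed

\section{Reduction in two special cases}\label{sec:special}

\subsection{The heights alone}

Take $r=0$ and set every spectral variable to $0$. Then
\[
g_\ell=1,\qquad G_\ell(\zeta,\zeta')=\frac{z_\ell-1}{\zeta-\zeta'}+y_\ell .
\]
With these values, the expression in square brackets in \eqref{eq:main} is the joint density of $\he(q_1),\ldots,\he(q_m)$, for every $\h\in\uc$. To see this, run the same proof without markers, using Lemma \ref{lm:key} with no markers and $\mu_\ell=0$ in place of Proposition \ref{prop:obs}. For compactly supported $\h$, it is therefore the mixed derivative in $\beta_1,\ldots,\beta_m$ of the formula of \cite{LL}.

\subsection{Two points}

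Take $m=2$ and $r\in\{0,1\}$. Let $\varphi_\sigma(\lambda)$ be the expression in square brackets in \eqref{eq:main} at $\mu_1^{(1)}=\lambda_1^{(2)}=\lambda$ and $\mu^{(2)}=(0,0)$. Definition \ref{def:T} reduces to
\[
\mathsf p_{12}=P_+\varphi_{12}(0),\qquad \mathsf p_{21}=P_-\varphi_{21}(0).
\]
For $r=1$, these are the densities of $\he(q_2)$ on the events that its maximizer in \eqref{eq:var} is, or is not, to the right of $\alpha_1$. For $r=0$, they split the two-time density according to whether the later geodesic passes to the right or to the left of the earlier point.

\end{document}
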